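\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,array}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fsl}{\mathfrak{sl}}
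\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Special cycles and modular forms on $G_2$]{Special cycles and modular forms on $G_2$ \\ a Kudla--Millson theorem for exceptional dual pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the classes of Hilbert modular threefolds in Siegel sixfolds are Fourier coefficients of a modular form on $G_2$, and that the same holds for the analogous cycles attached to $\SL_3$ and to the split $F_4$. The dual pair $\SL_2\times F_{4,1}$ gives, by the same method, modular forms of weight 12 whose coefficients are geodesic cycles in Cayley hyperbolic manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $J$ be one of three split cubic Jordan algebras over $\Q$: the $3\times 3$ matrices, the self-adjoint endomorphisms of the symplectic space $\Q^6$, or the split Albert algebra. Its dimension is $3+6k$, with $k=1,2,4$. Let $J_\Z$ be its standard split order. A simply connected group $H$ acts on $J$ by automorphisms, and forms a dual pair
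\[
G\times H\subset E
\]
with the split group $G$ of type $G_2$, where $E$ is split and simply connected. A subalgebra $\R^3\subset J\otimes\R$ determines a totally geodesic subspace of codimension $3k$ in the symmetric space $D$ of $H(\R)$, namely the symmetric space of its stabilizer:
\[
\begin{array}{c|c|c|c|c|c}
k & E & H & \text{stabilizer} & \dim D & \text{dimension of the subspace}\\ \hline
1 & E_6 & \SL_3 & \GL_1^2 & 5 & 2\\
2 & E_7 & \Sp_6 & \SL_2^3 & 12 & 6\\
4 & E_8 & F_4 & \Spin(4,4) & 28 & 16
\end{array}
\]
Summing over the embeddings of a totally real cubic ring $A$ into $J_\Z$, we get a cycle $Z(A)$ on an arithmetic quotient $X=\Gamma\backslash D$. For $k=1$ it is a union of flats, which are closed tori if $A$ is an order in a field. For $k=2$ it is the locus of abelian threefolds with real multiplication by $A$.

Totally real cubic rings also index the Fourier coefficients of modular forms on $G_2$ \cite{GGS}. We shall prove that \emph{the classes $[Z(A)]$, suitably weighted, are the Fourier coefficients of a modular form on $G_2$, of weight $k$, with values in $H^{3k}(X,\C)$}. The precise statement, which allows congruence conditions, is Theorem \ref{T:main}. The method also applies to the dual pair $\SL_2\times F_{4,1}$ of \cite{Sa}. There the cycles are octonionic lines in quotients of the Cayley hyperbolic plane, and their generating series is an elliptic modular form of weight 12 (Theorem \ref{T:cayley}).

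\medskip

Results of this kind began with Shintani \cite{Sh} and Hirzebruch--Zagier \cite{HZ}. Kudla and Millson \cite{KM86,KM90} proved them for classical groups, using the Weil representation. See \cite{GT} for a recent survey, and \cite{Yao} for an application of their theorem to Noether--Lefschetz cycles on Siegel varieties. For exceptional dual pairs, modularity is known when $H(\R)$ is compact, so that $X$ is finite and the coefficients count embeddings \cite{EG,GGS,Po2}. Gross and Savin \cite{GrS} proposed that Hilbert modular threefolds should account for the Hodge classes on Siegel sixfolds that come from $G_2$. The relation between Fourier coefficients of a theta lift and periods over the stabilizer is studied in \cite{GrS,GJ}, and the classes of these threefolds in \cite{CLR}. As far as we know, no generating series of cycles of positive dimension has previously been shown to be modular on $G_2$.

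We follow the plan of Kudla and Millson. It asks for a cocycle with values in the minimal representation of $E(\R)$ which is holomorphic up to a coboundary, and whose Fourier coefficients are Thom forms. Without a Weil representation there is no ready formula for such a cocycle, and constructing it is our main task. We use a see-saw in which a compact subgroup of $G$ is paired with a group $M$ containing $H$. See-saws with a compact member go back to Howe \cite{Ho}. They were applied to exceptional pairs in \cite{Li97}, and they underlie the recent proofs of Howe duality in \cite{Sa,BLS,Sa2}. Building a form on a larger group and then restricting it is also an idea from \cite{KM86}. On $M$ the cocycle is the determinant of a tautological isotropic subspace, and its holomorphy follows from the sign of one Casimir eigenvalue.

The theorems concern the cohomology of the open manifold $X$. We make no claim about Chow groups or compactifications. The modular forms also have coefficients of discriminant zero, which we do not identify geometrically.

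\section{Main results}\label{S:main}

Gothic letters denote complex Lie algebras. Let $\la\, ,\ra$ be the invariant form on $\fe$ for which the roots have squared length 2. The highest root of $G$ is also that of $E$, and it defines a grading $\fe=\bigoplus_{j=-2}^2\fe(j)$ and Heisenberg parabolic subgroups $LN\subset G$ and $L_EN_E\subset E$. We have $L\cong\GL_2$ and $H\subset L_E$, and the groups $N$ and $N_E$ have the same center $N'$. Let $\lambda$ be the character of $L_E$ on $\fe(2)$, and let $L^+$ be the identity component of $L(\R)$.

We recall the standard description of $\fe(-1)$; see \cite{MS,GGS,Po}. Its rational points form the space $\Q\oplus J\oplus J\oplus\Q$, with the lattice $\Lambda=\Z\oplus J_\Z\oplus J_\Z\oplus\Z$. A real element $x$ defines the character $\psi_x(\exp Y)=e^{2\pi i\la x,Y\ra}$ of $N_E(\R)$. The restriction of $\psi_x$ to $N(\R)$ is $\psi_{f_x}$, where $f_x\in\fg(-1)$ is the binary cubic form
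\[
f_x=au^3+\tr(B)u^2v+\tr(C)uv^2+dv^3,\qquad x=(a,B,C,d).
\]
Let $\Omega$ be the set of real elements of $\fe(-1)$ that lie in the minimal nilpotent orbit $\cO_{\min}$. It is one $L_E(\R)$-orbit, and its elements with $a\ne0$ are the $a(1,t,t^\#,\det t)$ with $t\in J\otimes\R$. Put $\Omega_f=\{x\in\Omega : f_x=f\}$.

Assume that $f$ has positive discriminant. For $x\in\Omega_f$ the elements $1,B,C$ span a subalgebra $\R^3$, which does not change if $x$ is moved by $L(\R)$. The stabilizer $H_x$ of $x$ in $H$ is the pointwise stabilizer of this subalgebra. Since $H(\R)$ is transitive on ordered frames of primitive idempotents, it is transitive on $\Omega_f$. Let $D_x\subset D$ be the set of Cartan involutions that preserve $\fh_x$. As $\fh_x$ is its own normalizer in $\fh$, this is a single orbit of $H_x(\R)^0$, a totally geodesic subspace of codimension $3k$.

The group $H_x(\R)$ preserves the orientation of the normal bundle of $D_x$. Indeed, it is connected if $k=2,4$, and if $k=1$ it acts on three normal lines by signs whose product is 1. The group $L^+$ is transitive on forms of positive discriminant, with stabilizers of order three. So the normal bundles of all the $D_x$ have an $L^+\times H(\R)$-invariant orientation, unique up to one global sign. We fix it, taking the complex orientation if $k=2$.

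Fix $x^0=(1,t,t^\#,\det t)$, where $t$ is diagonal with distinct entries. The diagonal subalgebra of $J$ gives a subalgebra $\fd$ of type $D_4$, with $\fg\subset\fd\subset\fe$ and $x^0\in\fd$. Its centralizer is $\fc=\fh_{x^0}$. Extend a Cartan involution of $\fg$ that reverses the grading to $\fd$, and then to $\fe$. The resulting involution $\theta$ preserves $\fh$ and $\fc$, so it gives a base point $z_0\in D_{x^0}$. Let $K$, $K_G$, $K_H$ be the corresponding maximal compact subgroups, and $\fp$, $\fp_G$, $\fp_H$ the $(-1)$-eigenspaces. For real $x$ put $|x|^2=-\la x,\theta x\ra$.

\medskip

We need two known results. The first is the Fourier expansion of the minimal theta function. For $x\in\Lambda$, let $\sigma_k(x)$ be the sum of $n^k$ over all $n\geq1$ such that $x\in n\Lambda$. For $x\in\Omega$ define a function on $E(\R)=N_E(\R)L_E(\R)K$ by
\begin{equation}\label{E:whit}
\cW_x(nl\kappa)=\psi_x(n)\,|\lambda(l)|^{k+1}F(|l^{-1}x|),\qquad F(r)=r^{-k/2}K_{k/2}(2\pi r).
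\end{equation}
There is a $K$-invariant automorphic form $\vartheta$ on $E(\Z)\backslash E(\R)$, generating the minimal $(\fe,K)$-module $\Pi$, whose constant term along $N'$ is
\begin{equation}\label{E:theta}
\vartheta_{N'}=\vartheta_{N_E}+\sum_{x\in\Lambda\cap\Omega}\sigma_k(x)\,\cW_x .
\end{equation}
The form $\vartheta$ is constructed in \cite{GRS}. By \cite[Theorem A]{GGKPS}, its non-constant coefficients along $N_E$ are supported on $\Omega$ and are translates of Whittaker coefficients for one simple root. These are computed in \cite[Appendix A]{FKP}; see also \cite{GKP,KP}.

Observe that $\cW_{lx}(lg)=|\lambda(l)|^{k+1}\cW_x(g)$ for $l\in L_E(\R)$. Hence every $\cW_x$ generates a copy of $\Pi$. We write $\cW_x(v)$ for the function that corresponds to $v\in\Pi$.

The second result concerns modular forms. Let $U$ be the two-dimensional representation of the long root $\SU(2)\subset K_G$, and put $V=S^{2k}U$. We have $\fp_G=U\otimes W_G$ with $\dim W_G=4$. Let $\Phi:G(\R)\to V$ be a smooth function such that $\Phi(g\kappa)=\kappa^{-1}\Phi(g)$ for $\kappa\in K_G$. The Schmid operator sends $\Phi$ to the image $\cS\Phi$ of $\sum X_i\Phi\otimes X^i$ under the projection $V\otimes\fp_G\to S^{2k-1}U\otimes W_G$. Here and below, $X_i$ and $X^i$ denote dual bases. Call $\Phi$ \emph{quaternionic} if it has moderate growth and $\cS\Phi=0$. For a congruence subgroup $\Gamma'$, the space $M_k(\Gamma')$ of modular forms of weight $k$ consists of the left $\Gamma'$-invariant quaternionic functions.

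Pollack \cite{Po} has proved the following, for every weight $k\geq 1$. The quaternionic functions that transform on the left under $N(\R)$ by $\psi_f$ vanish if $f$ has negative discriminant. If $f$ has positive discriminant, they are the multiples of an explicit function $W_f$, which satisfies
\begin{equation}\label{E:pollack}
W_{lf}(lg)=\lambda(l)^{k+1}W_f(g),\qquad l\in L^+.
\end{equation}
The Fourier coefficient $a_f(\Phi)$ is defined by writing the $\psi_f$-component of $\Phi$ as $a_f(\Phi)W_f$.

\medskip

Let $\rho:\Lambda/m\Lambda\to\C$ be any function, where $m\geq1$, and let $\Gamma\subset H(\Z)$ be a subgroup of finite index that preserves $\rho$. Put $\mu(x)=\sigma_k(x)\rho(x)$ and $X=\Gamma\backslash D$. For $f$ of positive discriminant define
\[
Z(f)=\sum_{x\in\Lambda\cap\Omega_f}\mu(x)\,D_x .
\]
This cycle is $\Gamma$-invariant and, by Lemma \ref{L:decay}, locally finite. So it has a class $[Z(f)]\in H^{3k}(X,\C)$. If $\Gamma$ has torsion, $X$ is regarded as an orbifold.

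\begin{thm}\label{T:main}
There are a congruence subgroup $\Gamma'\subset G(\Z)$ and a modular form
\[
\Theta\in M_k(\Gamma')\otimes H^{3k}(X,\C)
\]
such that $a_f(\Theta)=[Z(f)]$ for every rational $f$ of positive discriminant. If $\rho$ is constant, we can take $\Gamma'=G(\Z)$.
\end{thm}

\begin{proof}
Identify $\fp_H$ with its dual. By Proposition \ref{P:cocycle}, there is a relative Lie algebra cocycle
\[
\varphi\in(\Pi\otimes V\otimes\wedge^{3k}\fp_H)^{K_G\times K_H}
\]
such that $\cS\varphi=d\eta$ for some cochain $\eta$. For $g\in G(\R)$, the function $h\mapsto\cW_x(\varphi)(gh)$ on $H(\R)$ is a closed $V$-valued $3k$-form on $D$. Denote it by $\omega_x(g)$. By Proposition \ref{P:thom}, after multiplying $\varphi$ by a non-zero constant,
\begin{equation}\label{E:thom}
\sum_{x\in\Lambda\cap\Omega_f}\mu(x)\,\omega_x(g)-W_f(g)\,\delta_{Z(f)}
\end{equation}
is the differential of a $\Gamma$-invariant current, for all $f$ of positive discriminant.

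The functions $x\mapsto\psi_x(n)$, for $n\in N_E(\Q)$, span all periodic functions on $\Lambda$. So a finite linear combination $\vartheta^\rho$ of left translates of $\vartheta$ has the expansion \eqref{E:theta} with $\mu$ in place of $\sigma_k$. It is invariant under a principal congruence subgroup of $E(\Z)$. Let $\Gamma'$ be the intersection of that subgroup with $G(\Z)$. After averaging over $\Gamma$, we can assume that $\vartheta^\rho$ is also $\Gamma$-invariant. If $\rho$ is constant we take $\vartheta^\rho=\rho\vartheta$.

Now $h\mapsto\vartheta^\rho(\varphi)(gh)$ is a closed form $\Theta(g)$ on $X$. Let $\beta$ be a closed compactly supported form of complementary degree, and put
\[
\Theta_\beta(g)=\int_X\Theta(g)\wedge\beta .
\]
This function is $\Gamma'$-invariant and has moderate growth. The form $\cS\Theta(g)$ is exact on $X$, with primitive $\vartheta^\rho(\eta)$. Hence $\cS\Theta_\beta=0$, and $\Theta_\beta\in M_k(\Gamma')$. By \eqref{E:theta}, the $\psi_f$-component of $\Theta(g)$ is the sum in \eqref{E:thom}. Therefore $a_f(\Theta_\beta)=\int_{Z(f)}\beta$. The classes of the forms $\beta$ make up the dual of the finite-dimensional space $H^{3k}(X,\C)$, and the theorem follows.
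\end{proof}

Let us spell out the case $k=2$, $\rho=1$, $\Gamma=\Sp_6(\Z)$. Then $X$ is the moduli space $\mathcal A_3$ of principally polarized abelian threefolds. Integral forms $f$, up to $\GL_2(\Z)$, correspond to cubic rings $A_f$ \cite{GGS}. For a totally real cubic ring $A$, let $\mathcal Z(A)\to\mathcal A_3$ classify the threefolds with an action of $A$ by Rosati-symmetric endomorphisms, such that the first rational homology is free of rank two over $A\otimes\Q$.

\begin{cor}
There is a modular form $\Theta$ on $G_2$ of weight two and level one, with values in $H^6(\mathcal A_3,\C)$, such that for every totally real cubic ring $A=A_f$
\[
a_f(\Theta)=\sum_{A=\Z+nA'}n^2\,[\mathcal Z(A')].
\]
In particular, $a_f(\Theta)=[\mathcal Z(A)]$ if $A$ is Gorenstein.
\end{cor}

\begin{proof}
Let $f=au^3+bu^2v+cuv^2+dv^3$. We can assume that $a\neq0$. The points $x=a(1,t,t^\#,\det t)$ of $\Omega_f$ correspond to the self-adjoint actions of $A\otimes\R$, free of rank two, in which the root $\alpha$ of $f(u,1)$ acts by $-t$. Then $B=-a\alpha$ and $C=a\alpha^2+b\alpha+c$, so $1,B,C$ is a basis of $A$. Thus $x\in\Lambda$ exactly when $A$ maps into $J_\Z$. Moreover, $D_x$ consists of the complex structures that commute with $A$. So the sum of the $D_x$ over $x\in\Lambda\cap\Omega_f$ descends to $\mathcal Z(A)$. It remains to expand $\sigma_2(x)$ and to use $A_{nf}=\Z+nA_f$.
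\end{proof}

This form is not zero. Indeed, the class of the locus of products of three elliptic curves is a non-zero multiple of the cube of the Hodge class \cite{vdG}, and that cube does not vanish in $H^6(\mathcal A_3,\Q)$ \cite{Ha}. For $k=1$, pairing $\Theta$ with a compactly supported class gives a cubic analogue of the Shintani lift: the periods of the class over the flats of totally real cubic orders are the coefficients of a modular form of weight one on $G_2$.

\section{Constructing the cocycle}\label{S:cocycle}

We use the following standard facts about $\Pi$; see \cite{BK,LS}. The $K$-module $\fp$ is irreducible, and $\cO=\fp\cap\cO_{\min}$ is its cone of highest weight vectors. We have $\Pi=\bigoplus_{n\geq0}\Pi_n$, where the $K$-type $\Pi_n$ is the space of homogeneous polynomial functions of degree $n$ on $\cO$. We write $v(y)$ for the value of $v\in\Pi_n$ at $y\in\cO$. An element $Y\in\fp$ maps $\Pi_n$ to $\Pi_{n+1}\oplus\Pi_{n-1}$, and the first component is multiplication by $\la Y,y\ra$. The annihilator of $\Pi$ is the Joseph ideal, whose associated graded ideal is the ideal of $\cO_{\min}$ \cite{Ga}. Finally, every $y\in\cO_{\min}$ satisfies
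\begin{equation}\label{E:extremal}
[y,[y,z]]=-2\la y,z\ra\,y\qquad\text{for all } z\in\fe .
\end{equation}

Let $M$ be the centralizer of the long root $\SU(2)\subset K_G$. It has type $A_5$, $D_6$ or $E_7$, and it fits into the see-saw
\[
\xymatrix@R=16pt{G\ar@{-}[d]\ar@{-}[dr] & M\ar@{-}[d]\ar@{-}[dl]\\ \SU(2) & H}
\]
The Cartan decomposition of $\fd$ is
\[
\fd=\big(\fsl(U)\oplus\fsl(U_1)\oplus\fsl(U_2)\oplus\fsl(U_3)\big)\oplus (U\otimes U_1\otimes U_2\otimes U_3),
\]
where the $U_i$ are two-dimensional, and the short root $\fsl_2\subset\fk_G$ is diagonal in the last three factors. We read the indices $1,2,3$ modulo 3. The triality model \cite{LM} gives
\begin{equation}\label{E:triality}
\fe=\fd\oplus\fc\oplus\bigoplus_{i=1}^3\big((U\otimes U_i)\oplus (U_{i+1}\otimes U_{i+2})\big)\otimes V_i ,
\end{equation}
where the $V_i$ are the off-diagonal Peirce spaces of $J$, of dimension $2k$. Hence
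\[
\fe=\fsl(U)\oplus\fm\oplus (U\otimes W),\qquad W=(U_1\otimes U_2\otimes U_3)\oplus\bigoplus_i U_i\otimes V_i ,
\]
and $W_G$ is the space of $H$-invariants in $W$. Each $V_i$ is a split quadratic space, so $\theta$ decomposes it into $V_i^+\oplus V_i^-$, both of dimension $k$. We have
\[
\fp=\fp_M\oplus (U\otimes W^-),\qquad \fp_M=(\fp\cap\fc)\oplus\bigoplus_i U_{i+1}\otimes U_{i+2}\otimes V_i^- ,
\]
for a subspace $W^-\subset W$. For $y\in\fp$ let $y_M$ be its component in $\fp_M$. For $\xi\in U^*$ let $\xi(y)\in W^-$ be the contraction of the other component with $\xi$.

Let $(e_+,e_0,e_-)$ be a standard basis of $\fsl(U)$. The top eigenspace of $e_0$ on $\fp$ has eigenvalue 1 and is a copy of $W^-$. Thus $W^-$ is irreducible under $\fk_M$, and the part of $\cO$ in this eigenspace is the cone $\mathcal C\subset W^-$ of highest weight vectors. The cone $\mathcal C$ contains the pure tensors $a_1\otimes a_2\otimes a_3$. If $y\in\cO$, then its top component is a limit of points of $\cO$, under the torus generated by $e_0$ and by scalars. So $\xi(y)\in\mathcal C\cup\{0\}$ for all $\xi$. For $w\in\mathcal C$ define
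\[
T_w=\{Y\in\fp_M : [Y,w]=0\}^\perp\subset\fp_M .
\]

\begin{lemma}\label{L:nu}
The space $T_w$ is totally isotropic of dimension $3k$. There is a $\fk_M$-equivariant polynomial map $\nu:\mathcal C\to\wedge^{3k}\fp_M$, homogeneous of degree $2k$, such that $\nu(w)$ spans $\wedge^{3k}T_w$.
\end{lemma}

\begin{proof}
We can take $w=a_1\otimes a_2\otimes a_3$. It is killed by $\fc$. By \eqref{E:triality}, the element $b\otimes b'\otimes v$ of $U_{i+1}\otimes U_{i+2}\otimes V_i^-$ sends $w$ to $(b\wedge a_{i+1})(b'\wedge a_{i+2})\,a_i\otimes v$, up to a non-zero constant. Hence
\[
T_w=\bigoplus_i a_{i+1}\otimes a_{i+2}\otimes V_i^- ,
\]
which proves the first claim.

The line $\wedge^{3k}T_w$ is preserved by the parabolic subalgebra of $\fk_M$ that preserves $\C w$. This parabolic contains a Cartan subalgebra made of Cartan subalgebras of the three $\fsl(U_i)$ and of $\fk\cap\fc$. Each $a_i$ occurs $2k$ times in $\wedge^{3k}T_w$. The algebra $\fk\cap\fc$ acts trivially on $\wedge^kV_i^-$, since it preserves a non-degenerate form on $V_i^-$. So the weight of $\wedge^{3k}T_w$ is $2k$ times the weight of $w$. It follows that this line generates a copy of the Cartan component of $S^{2k}W^-$. We define $\nu(w)$ to be the image of $w^{2k}$ in that copy.
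\end{proof}

\begin{lemma}\label{L:tangent}
If $y\in\cO$ and $w=\xi(y)\neq0$, then $y_M\in T_w$.
\end{lemma}

\begin{proof}
Choose the basis of $\fsl(U)$ so that, in the decomposition $y=y_{-1}+y_0+y_1$ under $e_0$, the component $y_1$ corresponds to $w$. Then $y_0=y_M$. Apply \eqref{E:extremal} with $z=e_-$. Since $\la y,e_-\ra=0$, the part of weight $-1$ reads $[[y_0,y_1],e_-]=0$. Hence $[y_0,y_1]=0$. Next take $z$ of weight $-1$ with $\la y_1,z\ra\neq0$. The part of weight 0 of \eqref{E:extremal} now reads
\[
2[y_1,[y_0,z]]=-2\la y_1,z\ra\, y_0 .
\]
So $y_0\in[y_1,\fe]$, and $y_0$ is orthogonal to the centralizer of $y_1$.
\end{proof}

Let $\Pi[j]=(\Pi\otimes S^jU)^{\fsl(U)}$. This is the lift of the type $S^jU$, a module for $(\fm,\fk_M)$. The eigenvalues of $e_0$ on $\Pi_n$ are at most $n$, so $\Pi_n$ contributes to $\Pi[j]$ only if $n\geq j$. Regard $V$ as the space of polynomials of degree $2k$ in $\xi\in U^*$. The formula
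\begin{equation}\label{E:phi}
\varphi_M(y,\xi)=\nu(\xi(y))
\end{equation}
defines a non-zero element $\varphi_M\in(\Pi[2k]\otimes\wedge^{3k}\fp_M)^{\fk_M}$, with coefficients in $\Pi_{2k}$. Let $\Delta_M$ and $\Delta_U$ be the Casimir elements of $\fm$ and $\fsl(U)$, formed with $\la\, ,\ra$.

\begin{lemma}\label{L:casimir}
The cochain $\varphi_M$ is closed, and $\Delta_M$ acts on $\Pi[j]$ by the scalar
\[
\tfrac32\big(j(j+2)-2k(2k+2)\big).
\]
\end{lemma}

\begin{proof}
On the relative cochains we have the differential $d=\sum X_i\otimes (X^i\wedge\cdot)$ and the operator $d^*=\sum X_i\otimes\iota(X^i)$, where the sums are over a basis of $\fp_M$. Since $\Pi_{2k-1}$ does not contribute to $\Pi[2k]$, both $d\varphi_M$ and $d^*\varphi_M$ have coefficients in $\Pi_{2k+1}$. As polynomials, they are
\[
y_M\wedge\nu(\xi(y))\qquad\text{and}\qquad\iota(y_M)\,\nu(\xi(y)).
\]
Both vanish, by Lemmas \ref{L:nu} and \ref{L:tangent}. Kuga's identity $dd^*+d^*d=\Delta_M$ \cite[Chapter II]{BW} now gives $\Delta_M\varphi_M=0$.

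Next let $y\in\cO_{\min}$. Denote by $q_U$, $q_M$, $q_W$ the values of $\la\, ,\ra$ on its components in $\fsl(U)$, $\fm$ and $U\otimes W$. Their sum is $\la y,y\ra=0$. Put $z=X_i$ in \eqref{E:extremal}, pair with $X^i$, and sum over a basis of $\fsl(U)$. This gives $\la y,\Delta_Uy\ra=-2q_U$. As $\Delta_U$ acts on $S^jU$ by $j(j+2)/2$, we get $4q_U+\frac32q_W=-2q_U$. Hence $q_M=3q_U$.

Thus the symbol of $\Delta_M-3\Delta_U$ vanishes on $\cO_{\min}$. Modulo the Joseph ideal, $\Delta_M-3\Delta_U$ is therefore equal to an element of $\C\oplus\fe$ that commutes with $\fsl(U)\oplus\fm$. Such an element is a constant, and the equation $\Delta_M\varphi_M=0$ determines it.
\end{proof}

The relation between the two Casimir elements is a special case of the correspondence of infinitesimal characters \cite{Li99}. Let $\cN\subset\fp_H$ be the real normal space to $D_{x^0}$ at $z_0$.

\begin{prop}\label{P:cocycle}
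Let $\varphi$ be the restriction of $\varphi_M$ to $\fp_H$. Then:
\begin{enumerate}
\item $\varphi$ is a $K_G\times K_H$-invariant cocycle, and $\cS\varphi$ is a coboundary.
\item Let $y\in\cO\cap\fd$, and assume that no non-zero element of $\cN\otimes\C$ commutes with $y$. Then $\varphi(y)$ does not vanish on $\wedge^{3k}\cN$.
\end{enumerate}
\end{prop}

\begin{proof}
The cochain $\varphi$ is closed because $\varphi_M$ is. It is invariant because $\fk_G\oplus\fk_H\subset\fsl(U)\oplus\fk_M$.

In the definition of $\cS$, replace $\fp_G=U\otimes W_G$ by all of $U\otimes W$. We get an $\fm$-equivariant map
\[
\cS_M:\Pi[2k]\to\Pi[2k-1]\otimes W .
\]
So $\cS_M\varphi_M$ is a cocycle with values in $\Pi[2k-1]\otimes W$. By Lemma \ref{L:casimir}, $\Delta_M$ acts on $\Pi[2k-1]$ by a negative scalar. On the finite-dimensional module $W^*$ its eigenvalues are non-negative. By Wigner's lemma \cite[Chapter I]{BW},
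\[
H^*(\fm,\fk_M;\Pi[2k-1]\otimes W)=\mathrm{Ext}^*_{(\fm,\fk_M)}(W^*,\Pi[2k-1])=0 .
\]
Hence $\cS_M\varphi_M=d\eta_M$ for some $\eta_M$. Restrict this equation to $\fp_H$ and apply the $H$-equivariant projection $W\to W_G$. The result is $\cS\varphi=d\eta$.

In (2), the element $y$ is a minimal nilpotent element of $\fd$ that lies in $\fp\cap\fd$. So it is a pure tensor $u\otimes w$ with $w=a_1\otimes a_2\otimes a_3$, and $\varphi_M(y,\xi)=\xi(u)^{2k}\nu(w)$. The hypothesis says that $\cN\otimes\C$ meets $T_w^\perp$ trivially. Both $\cN$ and $T_w$ have dimension $3k$, so they are perfectly paired.
\end{proof}

\section{Computing Fourier coefficients}\label{S:fourier}

We now prove that the forms $\omega_x(g)$ are non-zero multiples of Thom forms. We shall not need a closed formula for them, only the leading term at infinity. Put $\ell_x(v)=\cW_x(v)(1)$, so that
\begin{equation}\label{E:ell}
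\cW_x(v)(l)=|\lambda(l)|^{k+1}\ell_{l^{-1}x}(v),\qquad l\in L_E(\R).
\end{equation}
The unit vectors in $\Omega$ form a compact manifold. For such a vector $x$, let $x'=-\theta x$ and
\[
y(x)=[x,x']+i(x+x').
\]
This is a nilpotent element of the root $\fsl_2$ generated by $x$ and $x'$, and it lies in $\fp$. So $y(x)\in\cO$.

\begin{lemma}\label{L:symbol}
Let $v\in\Pi_n$. Uniformly in the unit vector $x\in\Omega$, as $r\to\infty$,
\[
\ell_{rx}(v)=F(r)\big((2\pi r)^n\,v(y(x))+O(r^{n-1})\big).
\]
For every large enough $A$, we have $\ell_x(v)=O(|x|^{-A})$ on all of $\Omega$.
\end{lemma}

\begin{proof}
Write $Y\in\fp$ as $Y_N+Y_L+Y_K$, with $Y_N$ in the Lie algebra of $N_E$, $Y_L\in\fe(0)\cap\fp$ and $Y_K\in\fk$. By \eqref{E:ell}, as functions of $x\in\Omega$,
\[
\ell_x(Yv)=\big(2\pi i\la x,Y_N\ra+(k+1)\,d\lambda(Y_L)-\partial_{[Y_L,x]}\big)\ell_x(v)+\ell_x(Y_Kv).
\]
In polar coordinates $rx$, the radial part of the vector field $\partial_{[Y_L,\cdot\,]}$ is $\la Y_L,[x,x']\ra\,r\partial_r$. By induction on $n$, if $v\in\Pi_0\oplus\dots\oplus\Pi_n$, then $\ell_{rx}(v)$ is a finite sum of terms
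\[
b(x)\,r^p\,(r\partial_r)^jF(r),\qquad p+j\leq n,
\]
with $b$ smooth. The function $(r\partial_r)^jF$ is bounded by a power of $r^{-1}$ near 0, and equals $F(r)((-2\pi r)^j+O(r^{j-1}))$ at infinity. This gives the bound.

It also shows that passing from $v$ to $Yv$ multiplies the leading term by
\[
2\pi i r\la x,Y_N\ra+2\pi r\la Y_L,[x,x']\ra=2\pi r\la Y,y(x)\ra .
\]
Since $Y$ acts on the associated graded module by multiplication by $\la Y,y\ra$, the asymptotic formula follows by induction.
\end{proof}

Let $r_x(z)$ be the distance from $z\in D$ to $D_x$.

\begin{lemma}\label{L:decay}
The function $Y\mapsto|e^{-Y}x^0|$ on $\cN$ has a unique minimum, at $0$, and this minimum is non-degenerate. The function is at least $\epsilon e^{\epsilon|Y|}$ for some $\epsilon>0$. Moreover, for a fixed $f$ of positive discriminant:
\begin{enumerate}
\item The number of $x\in\Lambda\cap\Omega_f$ with $r_x(z)\leq r$ is $O(e^{Cr})$ for some $C$, locally uniformly in $z$.
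\item For $v\in\Pi$ and every $A$, we have $\cW_x(v)(gh)=O(e^{-Ar_x(hz_0)})$, uniformly in $x\in\Omega_f$ and $h\in H(\R)$, and locally uniformly in $g\in G(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\in\cN$ be a unit vector. Write $x^0=\sum x_j$, where the $x_j$ are orthogonal eigenvectors of $\ad\,Y$ with eigenvalues $m_j$. Then $|e^{-sY}x^0|^2=\sum e^{-2sm_j}|x_j|^2$ is convex in $s$. We have
\[
\sum m_j|x_j|^2=-\la Y,[x^0,\theta x^0]\ra=0,\qquad \sum m_j^2|x_j|^2=|[Y,x^0]|^2\geq c_1>0 .
\]
The first holds because $\fd$ is orthogonal to $\fh$, and the second because $\cN$ meets $\fc$ trivially. This proves the claims about the minimum. The $m_j$ are bounded, so $\sum_{m_j<0}|m_j||x_j|^2=\frac12\sum|m_j||x_j|^2$ is bounded below. Hence some $j$ has $m_j\leq-\epsilon$ and $|x_j|\geq\epsilon$, with $\epsilon$ independent of $Y$. This gives the lower bound.

Now $H(\R)=H_{x^0}(\R)\exp(\cN)K_H$, and $\Omega_f=lH(\R)x^0$ for some $l\in L^+$. So for $x\in\Omega_f$, the norm $|h^{-1}x|$ lies between two growing exponential functions of $r_x(hz_0)$. The upper bound gives (1), by counting lattice points. The lower bound gives (2), by \eqref{E:ell}, Lemma \ref{L:symbol} and the decomposition $G(\R)=N(\R)L^+K_G$.
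\end{proof}

The exponential map identifies the normal bundle of $D_x$ with $D$. Give this bundle the metric defined by its invariant connection. The differentials of the exponential map and of its inverse grow at most exponentially in $r_x$. So, in either metric, $\omega_x(g)$ and its derivatives in $g$ decay faster than any exponential of $r_x$. The same holds for the form $\eta_x(g)$ obtained from $\eta$.

Let $I_x(g)$ be the integral of $\omega_x(g)$ over a normal fiber. It does not depend on the fiber, because $H_x(\R)$ preserves $\omega_x(g)$ and is transitive on $D_x$. Since $H(\R)$ is transitive on $\Omega_f$, it depends only on $f=f_x$. We denote it by $I_f(g)$.

\begin{lemma}\label{L:integral}
There is a constant $c\neq0$ such that $I_f=cW_f$ for all $f$ of positive discriminant.
\end{lemma}

\begin{proof}
The function $I_f$ transforms by $\psi_f$ on the left, and in the required way under $K_G$ on the right. Since $\cS\omega_x=d\eta_x$, Stokes' theorem on the fiber gives $\cS I_f=0$. Let $f^0=f_{x^0}$. By Lemma \ref{L:symbol}, for $l\in L^+$ and large $A$,
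\[
|I_{f^0}(l)|\ll\lambda(l)^{k+1}\|l\|^A\int_{\cN}|e^{-Y}x^0|^{-A}e^{C|Y|}\,dY,
\]
with $C$ independent of $A$. The integral converges by Lemma \ref{L:decay}. So $I_{f^0}$ is quaternionic, and $I_{f^0}=cW_{f^0}$ for some $c$ by Pollack's theorem. The functions $I_f$ satisfy the same relation \eqref{E:pollack} as the $W_f$. Hence $I_f=cW_f$ for all $f$, with the same $c$.

To prove that $c\neq0$, we let $s\to\infty$ in $I_{sf^0}(1)$. Put $p(Y)=|e^{-Y}x^0|$ and $y=y(x^0/|x^0|)$. By Lemma \ref{L:symbol},
\[
I_{sf^0}(1)=\int_{\cN}F(sp(Y))\,(2\pi sp(Y))^{2k}\,b_s(Y)\,dY .
\]
Here $b_s$ has at most exponential growth, uniformly in $s\geq1$, and converges locally uniformly to a continuous function $b$. The value $b(0)$ is $\varphi(y)$ evaluated on an oriented orthonormal basis of $\cN$. By Lemma \ref{L:decay} and Laplace's method,
\[
\lim_{s\to\infty}\frac{I_{sf^0}(1)}{s^{2k-3k/2}F(sp(0))}=c_2\,b(0),\qquad c_2>0.
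\]
We have $y\in\cO\cap\fd$, and the component of $y$ in $\fe(-1)$ is a non-zero multiple of $x^0$. Since $\fh\subset\fe(0)$, an element of $\fh$ that commutes with $y$ commutes with $x^0$, and so lies in $\fc$. Thus $b(0)\neq0$, by part (2) of Proposition \ref{P:cocycle}.
\end{proof}

\begin{prop}\label{P:thom}
Scale $\varphi$ so that $c=1$. Then, for $f$ of positive discriminant and $g\in G(\R)$, the current \eqref{E:thom} is the differential of a $\Gamma$-invariant locally integrable form on $D$.
\end{prop}

\begin{proof}
Let $x\in\Omega_f$, and write $\omega=\omega_x(g)$ and $r=r_x$. Let $m_s$ be multiplication by $s$ on the normal bundle of $D_x$, and let $R$ be the Euler vector field. Since $\omega$ is closed,
\[
m_s^*\omega-\omega=d\int_1^s m_t^*(\iota_R\omega)\,\frac{dt}{t}.
\]
For a test form $\beta$ we have $\int m_s^*\omega\wedge\beta=\int\omega\wedge m_{1/s}^*\beta$. By dominated convergence, this tends to $I_f(g)\int_{D_x}\beta$ as $s\to\infty$.

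In the connection metric, $|m_t^*(\iota_R\omega)|\ll t^{3k}re^{-2Atr}$ for $t\geq1$ and every $A>0$. Therefore
\[
\zeta_x=-\int_1^\infty m_t^*(\iota_R\omega)\,\frac{dt}{t}\qquad\text{satisfies}\qquad|\zeta_x|\ll r^{1-3k}e^{-Ar},
\]
uniformly in $x\in\Omega_f$. As $D_x$ has codimension $3k$, the integral converges in $L^1_{\rm loc}$. By Lemma \ref{L:integral},
\[
d\zeta_x=\omega_x(g)-W_f(g)\,\delta_{D_x}.
\]
The construction is canonical, so $h^*\zeta_{hx}=\zeta_x$ for $h\in H(\R)$. The function $\mu$ is bounded on $\Lambda\cap\Omega_f$, because $x\in n\Lambda$ forces $n$ to divide $f$. By part (1) of Lemma \ref{L:decay}, the sum $\sum\mu(x)\zeta_x$ over $x\in\Lambda\cap\Omega_f$ converges in $L^1_{\rm loc}$. It is the required form.
\end{proof}

This completes the proof of Theorem \ref{T:main}.

\section{The Cayley plane}

In this section $J$ is the algebra of $3\times3$ hermitian matrices over the definite rational octonions, with trace form $(\, ,)$, and $\Lambda\subset J$ is the lattice given by Coxeter's order. The group $E$ is the form of $E_7$ that acts on the tube domain of $J$. It contains the product $\SL_2^3$ attached to the three diagonal entries. We embed $G=\SL_2$ diagonally in this product, after conjugating the third factor by $\mathrm{diag}(1,-1)$. Its dual group $H$ is the stabilizer of the determinant and of $\mathbf e=\mathrm{diag}(1,1,-1)$. Thus $H(\R)=F_{4,1}$, and $D$ is the Cayley hyperbolic plane. This is the pair studied in \cite{Sa}.

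Let $\Omega$ be the cone of positive semi-definite elements of rank one, and let $\Omega_n$ be the subset where $(x,\mathbf e)=n$. For $n>0$, the group $H(\R)$ is transitive on $\Omega_n$, with connected stabilizer $\Spin(8,1)$. The corresponding $D_x$ is an octonionic line, of dimension 8 and codimension 8. We orient the normal bundles invariantly under $H(\R)$ and positive scalars. Let $\rho$ be a periodic function on $\Lambda$, preserved by a subgroup $\Gamma\subset H(\Z)$ of finite index. Put
\[
Z(n)=\sum_{x\in\Lambda\cap\Omega_n}\sigma_3(x)\rho(x)\,D_x .
\]

\begin{thm}\label{T:cayley}
There is a class $Z_0\in H^8(\Gamma\backslash D,\C)$ such that
\[
Z_0+\sum_{n\geq1}[Z(n)]\,e^{2\pi in\tau}
\]
is a holomorphic modular form of weight $12$ for a congruence subgroup of $\SL_2(\Z)$. If $\rho$ is constant, it is modular for $\SL_2(\Z)$.
\end{thm}

\begin{proof}
We go through the previous sections and indicate what changes.

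\smallskip

\emph{The theta function.} By \cite{Kim}, the series $\frac1{240}+\sum_{x\in\Lambda\cap\Omega}\sigma_3(x)e^{2\pi i(x,Z)}$ is a modular form of weight 4 for $E(\Z)$. It generates the holomorphic minimal representation $\Pi$. Now $L_EN_E$ is the Siegel parabolic subgroup, and $|x|=\tr(x)$ on $\Omega$. Formula \eqref{E:whit} holds, up to a character of $K$, for $l$ in the identity component of $L_E(\R)$ and with $F(r)=e^{-2\pi r}$. The character $|\lambda|^{k+1}$ is replaced by one that is trivial on $H$ and has the value $s^6$ at $\mathrm{diag}(s^{1/2},s^{-1/2})\in G$. The facts about $\Pi$ recalled in Section \ref{S:cocycle} still hold, with $\cO$ the cone of rank one elements in $\fp^-$, and with all $K$-types twisted by the character $\Pi_0$.

\smallskip

\emph{The cocycle.} Let $\gamma_1,\gamma_2,\gamma_3$ be the strongly orthogonal non-compact roots given by $\SL_2^3$. Then $\fp^\pm=\bigoplus_{i\leq j}J_{ij}^\pm$, where the roots in $J_{ij}^\pm$ restrict to $\pm(\gamma_i+\gamma_j)/2$. The character $\Pi_0$ has weight $2(\gamma_1+\gamma_2+\gamma_3)$. The subgroup $\SO(2)\subset G$ is generated by $e_0=\gamma_1^\vee+\gamma_2^\vee-\gamma_3^\vee$. Under $e_0$ we have
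\[
\fe=W_{-2}\oplus(\C e_0\oplus\fm)\oplus W_2,\qquad\fp_M=J_{13}^+\oplus J_{23}^+\oplus J_{13}^-\oplus J_{23}^- ,
\]
where $\fm$ has type $E_6$. Let $\Pi[j]$ be the $j$-eigenspace of $e_0$. The largest eigenvalue on $\Pi_n$ is $4+2n$.

For $y\in\cO$, let $w(y)$ be its component in $W_{-2}$. It lies in the null cone of $J_{11}^-\oplus J_{12}^-\oplus J_{22}^-$, the ten-dimensional representation of $[\fk_M,\fk_M]$. Define $T_w$ as before. If $w$ spans $J_{11}^-$, then $T_w=J_{13}^-$, which is isotropic of dimension 8. The weight of $\Pi_0\otimes\wedge^8T_w$ is
\[
2(\gamma_1+\gamma_2+\gamma_3)-4(\gamma_1+\gamma_3)=-4\gamma_1+2(\gamma_1+\gamma_2-\gamma_3).
\]
The last term vanishes on $\fm$, so this is four times the weight of $w$. As in Lemma \ref{L:nu}, we get a map $\nu$ of degree 4 with $\nu(w)$ spanning $\wedge^8T_w$. Then $\varphi_M(y)=\nu(w(y))$ lies in $(\Pi[12]\otimes\wedge^8\fp_M)^{\fk_M}$ and has coefficients in $\Pi_4$. They span the lowest piece $\tau(0,0)\oplus\dots\oplus\tau(4,0)$ of the lift of the weight 12 in \cite{Sa}.

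Since $\fp^-$ is abelian, $[y_M,w(y)]=0$. Taking $z\in W_2$ in \eqref{E:extremal}, we get $y_M\in T_{w(y)}$ when $w(y)\neq 0$, as in Lemma \ref{L:tangent}. The space $\Pi_3$ does not meet $\Pi[12]$. Hence $d\varphi_M=d^*\varphi_M=0$ and $\Delta_M\varphi_M=0$, as in Lemma \ref{L:casimir}.

\smallskip

\emph{Holomorphy.} Let $y\in\cO_{\min}$. Put $z=e_0$ in \eqref{E:extremal} and pair with $e_0$. We find that the form $\la\, ,\ra$ has the value $-\frac12\la y,e_0\ra^2$ on the component of $y$ in $W_{-2}\oplus W_2$. Since $\la e_0,e_0\ra=6$ and $\la y,y\ra=0$, it has the value $\frac13\la y,e_0\ra^2$ on the component in $\fm$. So $\Delta_M-\frac13e_0^2\in\C\oplus\C e_0$ modulo the Joseph ideal. The Weyl element of $G(\C)$ fixes $\Delta_M$ and changes the sign of $e_0$, so there is no linear term. Thus $\Delta_M$ acts on $\Pi[j]$ by $(j^2-144)/3$, which is negative for $j=10$.

Summing over a basis of $W_{-2}$ gives an $\fm$-equivariant map $\cS_M:\Pi[12]\to\Pi[10]\otimes W_2$. Its projection to the $H$-invariant line in $W_2$ is the lowering operator of $\fg$. By Wigner's lemma, as in Proposition \ref{P:cocycle}, the lowering operator sends the restriction $\varphi$ of $\varphi_M$ to a coboundary.

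\smallskip

\emph{Fourier coefficients.} Take $x^0=\mathrm{diag}(1,0,0)$. Then $[x^0,\theta x^0]$ lies in $J_{11}^+\oplus J_{11}^-$, so it is orthogonal to $\fp_H$. The element $y=y(x^0)$ spans $J_{11}^-$, so $w(y)=y$. Its centralizer in $\fh$ lies in $\fh_{x^0}$, and therefore $\varphi(y)$ does not vanish on $\wedge^8\cN$. These are the properties of $x^0$ used in Section \ref{S:fourier}. That section now applies with 8 in place of $3k$ and 4 in place of $2k$.

Pollack's theorem is replaced by an elementary fact. A function of weight 12 on $\SL_2(\R)$ that is killed by the lowering operator, and transforms by the $n$-th character of $N(\R)$, is a multiple of $(\mathrm{Im}\,\tau)^6e^{2\pi in\tau}$. These functions transform under the diagonal torus in the same way as the fiber integrals. So, as in Lemma \ref{L:integral}, the multiple is a non-zero constant independent of $n>0$.

The proof of Theorem \ref{T:main} now gives a holomorphic form of weight 12 and moderate growth, whose $n$-th coefficient is $[Z(n)]$ for $n>0$. Its coefficients for $n<0$ vanish by the growth condition, and $Z_0$ is its constant term.
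\end{proof}

\end{document}
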